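# ON THE SINGULARITIES OF THE THETA DIVISOR OF A PRYM–TYURIN VARIETY

Claude

*Autonomous unpublished manuscript*

## Introduction

All varieties are complex. Let $(A,\Theta)$ be a principally polarized abelian variety (ppav) of dimension $g$. It is a *Prym–Tyurin variety of exponent $m$* if it lies in a jacobian $JC$ whose theta divisor $\Theta_C$ induces $m$ times the polarization of $A$. The standard construction, due to Tyurin [T] and Kanev [K1], starts from an effective symmetric correspondence $D$ on $C$, without fixed points, whose endomorphism satisfies $(\gamma_D-1)(\gamma_D+m-1)=0$, and takes $A=\mathrm{Im}(1-\gamma_D)$. It produces jacobians for $m=1$ and Prym varieties for $m=2$. It also produces the general ppav of dimension six [ADFIO] and the intermediate jacobians of several Fano threefolds.

The first two cases run closely parallel; for the deformations of $C$ in $A$ this was shown by Lange and Sernesi [LS]. Much of their geometry rests on the singularities of $\Theta$. One has $\dim\mathrm{Sing}\,\Theta\ge g-4$ for jacobians [AM], and $\dim\mathrm{Sing}\,\Theta\ge g-6$ for Pryms ([Mu], [Be]). Beauville [B] and Debarre [D] proposed comparing the exponent with such invariants in general, and the two classical cases suggest the bound $g-2m-2$. We show that a much stronger bound holds, which depends only on the prime factors of $m$.

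**Theorem** *Let $(A,\Theta)$ be a Prym–Tyurin variety of exponent $m$ defined by a correspondence without fixed points or, more generally, such that a translate of $\Theta_C$ cuts on $A$ the divisor $m\Theta$. Then*
$$\dim\mathrm{Sing}\,\Theta\ \ge\ g-2p$$
*for every prime $p$ not dividing $m$.*

The codimension of the singular locus is therefore $O(\log m)$. For $p=2$ and $p=3$ we recover the two classical bounds, which are sharp. There is also a version for correspondences with fixed points (Theorem 3.1). As a special case we have:

**Corollary** *Under the same assumptions, if $\Theta$ is nonsingular then $m$ is divisible by every prime $p\le g/2$.*

Applied to curves of lines on threefolds, the Theorem gives bounds which to our knowledge are new:

**Corollary** *The theta divisor of the intermediate jacobian has a singular locus of dimension*

*(a) at least $20$ for every nonsingular quartic threefold ($g=30$);*

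*(b) at least $10$ for every nonsingular intersection of a quadric and a cubic in $\mathbf P^5$ ($g=20$);*

*(c) at least $38$ for every nonsingular sextic double solid ($g=52$).*

Exponents one and two are classified by the theorems of Matsusaka–Ran and of Welters [W]. For correspondences without fixed points we settle the next case, of which examples were studied in [LRR]:

**Theorem** *A Prym–Tyurin variety of exponent three defined by a correspondence without fixed points is a product of jacobians.*

There are five sections. In §1 we prove a topological criterion for $\Theta$ to be singular and test it on jacobians. In §2 we study the Picard bundles of $C$ on the complement of $\Theta$. In §3 we deduce the main result, and in §4 we treat exponent three. The applications to threefolds are in §5.

## 1. The case of jacobians

Let $\vartheta$ be an equation of $\Theta$, let $\theta\in H^2(A,\mathbf Z)$ be its class, and put $U=A\setminus\Theta$. For $0\le k\le g$ the class $\theta_k=\theta^k/k!$ is integral and indivisible. The empty set has dimension $-1$.

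**1.1 Lemma** *Let $k\ge1$ and $c$ be integers such that $c\,\theta_k$ restricts to zero in $H^{2k}(U,\mathbf Z)$. If $k$ does not divide $c$, then $\dim\mathrm{Sing}\,\Theta\ge g-2k$.*

**Proof.** Assume $\dim\mathrm{Sing}\,\Theta<g-2k$; in particular $g\ge 2k$. Let $Y\subset A$ be the intersection of $g-2k$ general very ample divisors. It misses $\mathrm{Sing}\,\Theta$. By Bertini's theorem $Y$ is nonsingular of dimension $2k$, and $S=Y\cap\Theta$ is a nonsingular ample divisor on $Y$. Consider the Gysin sequence
$$H^{2k-2}(S,\mathbf Z)\xrightarrow{\ i_*\ }H^{2k}(Y,\mathbf Z)\longrightarrow H^{2k}(Y\setminus S,\mathbf Z).$$
Since $Y\setminus S\subset U$, we have $c\,\theta_k|_Y=i_*\beta$ for some $\beta$.

As $2k-2<\dim S$, the Lefschetz hyperplane theorem gives $\beta=b|_S$ with $b\in H^{2k-2}(A,\mathbf Z)$. It also shows that $H^{2k}(A,\mathbf Z)\to H^{2k}(Y,\mathbf Z)$ is injective. Hence $c\,\theta_k=\theta\, b$, that is,
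$$\theta\cdot(c\,\theta_{k-1}-k\,b)=0 .$$
Multiplication by $\theta$ is injective on $H^{2k-2}(A,\mathbf Z)$, by the hard Lefschetz theorem and the absence of torsion. Therefore $c\,\theta_{k-1}=kb$. Since $\theta_{k-1}$ is indivisible, $k$ divides $c$. *qed*

The classical bound follows at once.

**1.2 Corollary** *If $(A,\Theta)$ is a jacobian, then $\dim\mathrm{Sing}\,\Theta\ge g-4$.*

**Proof.** A translate of $W_{g-2}$ lies in $\Theta$, and its class is $\theta_2$ by Poincaré's formula. Take $k=2$ and $c=1$. *qed*

*Remark.* The Lemma imitates the familiar proof that a nonsingular projective hypersurface of degree at least two contains no linear space of more than half its dimension.

## 2. The Picard bundles on the complement of $\Theta$

Let $C$ be a nonsingular connected projective curve of genus $h$, and let $f:C\to A$ be a morphism. For $b\in A$ put $Q_b=t_b^*\mathcal O(\Theta)\otimes\mathcal O(-\Theta)$. On $A\times C$ consider
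$$\mathcal P=\mu^*\mathcal O(\Theta)\otimes \mathrm{pr}_A^*\mathcal O(-\Theta)\otimes \mathrm{pr}_C^*f^*\mathcal O(-\Theta),\qquad \mu(a,x)=a+f(x).$$
It restricts to $P_a:=f^*Q_a$ on $\{a\}\times C$, and to $Q_{f(x)}$ on $A\times\{x\}$.

The transpose of $f_*:JC\to A$ is the homomorphism $u:A\to JC$ given by $u(a)=P_a^{-1}$. The conditions
$$f_*[C]=m\,\theta_{g-1},\qquad f_*u=m,\qquad u^*[\Theta_C]=m\,\theta$$
are equivalent (see [BL], Chapters 11 and 12). When they hold we say that $(C,f)$ has *exponent* $m$. Prym–Tyurin varieties are the case where $u$ is injective, but we will not need this assumption.

A divisor $D$ on $C\times C$ induces an endomorphism $\gamma_D$ of $JC$ through $y\mapsto\mathcal O(D)|_{C\times\{y\}}$. Put $N=uf_*$. We call $D$ a *Kanev correspondence* for $f$ if it is effective, does not contain the diagonal $\Delta$, and satisfies
$$\gamma_D=1-N .$$
Its *degree* is $\delta=D\cdot(C\times\{y\})$, and its *number of fixed points* is $n=D\cdot\Delta$. The transpose of $D$ is again a Kanev correspondence, because $N$ is symmetric. By [K1], the correspondences of the Introduction are Kanev correspondences with $n=0$, the map $u$ being the inclusion of $A$.

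Define $d:C\times C\to A$ by $d(x,y)=f(x)-f(y)$.

**2.1 Lemma** *If $D$ is a Kanev correspondence, there are line bundles $L$ and $M$ on $C$ such that*
$$\mathcal O(D-\Delta)\otimes d^*\mathcal O(\Theta)\cong L\boxtimes M .\tag{1}$$
*They satisfy $\deg L=\delta-1+\deg f^*\Theta$ and $\chi(L)+\chi(M)=n$.*

**Proof.** The restriction of $d^*\mathcal O(\Theta)$ to $C\times\{y\}$ is $f^*\mathcal O(\Theta)\otimes u(f(y))$, so this bundle induces $N$. The left side of (1) therefore induces $\gamma_D-1+N=0$, and the see-saw theorem gives (1). The degree of $L$ is read off on $C\times\{y\}$. Restricting (1) to $\Delta$ gives $L\otimes M\cong\omega_C(D|_\Delta)$, whence the last equality. *qed*

The next Proposition is the classical argument with the Szegő kernel (see [Fa]). For $n=0$ its conclusion is part of Kanev's extension of Riemann's theorem [K1].

**2.2 Proposition** *For every $a\in U$ we have $H^1(C,L\otimes P_a)=0$.*

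**Proof.** Let $\sigma_D$ and $\sigma_\Delta$ be equations of $D$ and $\Delta$. By (1) and the theorem of the cube,
$$S(a,x,y)=\frac{\sigma_D(x,y)}{\sigma_\Delta(x,y)}\ \vartheta\big(a+f(x)-f(y)\big)\tag{2}$$
is a rational section on $A\times C\times C$ of
$$\mathcal O(\Theta)_a\otimes(\mathcal P\otimes L)_{(a,x)}\otimes(\mathcal P^{-1}\otimes M)_{(a,y)} .$$
Fix $a\in U$ and a point $y$ with $(y,y)\notin D$. Then $S(a,\cdot,y)$ is a rational section of $L\otimes P_a$ with exactly one pole, which is simple and lies at $y$.

Let $\tau\in H^0(\omega_C\otimes L^{-1}\otimes P_a^{-1})$. The residue theorem applied to $\tau\cdot S(a,\cdot,y)$ gives $\tau(y)=0$. This holds for all but finitely many $y$, so $\tau=0$. We conclude by Serre duality. *qed*

**2.3 Corollary** *If $n=0$, then $\chi(L)=0$ and $\deg f^*\Theta=h-\delta$. If moreover $\Theta$ is irreducible, then $m=(h-\delta)/g$ is an integer and $(C,f)$ has exponent $m$.*

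**Proof.** Transposing $D$ interchanges the degrees of $L$ and $M$. So Proposition 2.2 gives both $\chi(L)\ge0$ and $\chi(M)\ge0$, and the first assertion follows from Lemma 2.1.

The locus $\Theta_L=\{\alpha\in JC: h^0(L\otimes\alpha^{-1})>0\}$ is then a translate of $\Theta_C$, and $u^{-1}(\Theta_L)\subset\Theta$. If $\Theta$ is irreducible, this forces $u^*\Theta_L=m\Theta$ for some integer $m\ge0$. Finally $\deg f^*\Theta=m\,\theta\cdot\theta_{g-1}=mg$. *qed*

**2.4 Proposition** *Let $(C,f)$ have exponent $m$, and let $L$ be any line bundle on $C$ such that $H^1(L\otimes P_a)=0$ for all $a\in U$. Then $m^k\theta_k$ restricts to zero in $H^{2k}(U,\mathbf Z)$ for every $k>\chi(L)$.*

**Proof.** Let $\xi$ be the class of $R\,\mathrm{pr}_{A*}(\mathcal P\otimes L)$ in the Grothendieck group of $A$. The usual Grothendieck–Riemann–Roch computation for Picard bundles ([ACGH], Chapter VIII, §2) gives
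$$\mathrm{ch}(\xi)=\chi(L)-u^*[\Theta_C]=\chi(L)-m\theta .\tag{3}$$
Thus $c(\xi)=e^{-m\theta}$. Since $H^*(A,\mathbf Z)$ has no torsion, the equality $c_k(\xi)=(-m)^k\theta_k$ holds in integral cohomology.

By cohomology and base change, $\xi|_U$ is the class of a vector bundle of rank $\chi(L)$. Its integral Chern classes vanish above the rank. *qed*

## 3. Sing $\Theta$ and the exponent

We can now prove the main result.

**3.1 Theorem** *Let $(C,f)$ have exponent $m$.*

*(a) If a translate of $\Theta_C$ pulls back under $u$ to the divisor $m\Theta$, then $\dim\mathrm{Sing}\,\Theta\ge g-2p$ for every prime $p$ not dividing $m$.*

*(b) If $f$ has a Kanev correspondence with $n$ fixed points, then $\dim\mathrm{Sing}\,\Theta\ge g-2k$ for every integer $k>n/2$ having a prime factor which does not divide $m$. In particular, for $n=0$ the conclusion of (a) holds.*

**Proof.** (a) The translate has the form $\Theta_L$ with $\chi(L)=0$. The hypothesis gives $H^0(L\otimes P_a)=H^1(L\otimes P_a)=0$ for $a\in U$. By Proposition 2.4 the class $m^p\theta_p$ vanishes on $U$. Since $p$ does not divide $m^p$, Lemma 1.1 applies.

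(b) After transposing $D$ if necessary, Lemma 2.1 gives $\chi(L)\le n/2<k$. By Propositions 2.2 and 2.4 the class $m^k\theta_k$ vanishes on $U$. Since $k$ does not divide $m^k$, Lemma 1.1 applies again. *qed*

**3.2 Corollary** *Assume the hypothesis of (a), or that of (b) with $n=0$. If $\Theta$ is nonsingular, then every prime $p\le g/2$ divides $m$.*

Taking $k=m+1$ in (b), we see that the bound suggested by the classical cases survives a certain number of fixed points:

**3.3 Corollary** *If $(C,f)$ has exponent $m\ge1$ and has a Kanev correspondence with at most $2m+1$ fixed points, then $\dim\mathrm{Sing}\,\Theta\ge g-2m-2$.*

*Remarks.* (i) Correspondences with fixed points were used by Ortega [O] to construct Prym–Tyurin varieties. Part (b) imposes no condition on the position of these points.

(ii) Engel, de Gaay Fortman and Schreieder proved that on a *very general* ppav the exponent of any curve is even for $g\ge4$, and divisible by six for $g\ge6$ ([EGS1], [EGS2]). Corollary 3.2 concerns a narrower class of curves, but it holds for every ppav with nonsingular theta divisor and involves all primes up to $g/2$.

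(iii) The Theorem fails if one assumes only that $A$ is a Prym–Tyurin variety. Let $g\ge4$. Since $\mathrm{Sp}_{2g}(\mathbf Z[1/3])$ is dense in $\mathrm{Sp}_{2g}(\mathbf R)$, there is an isogeny from a jacobian $JC_1$ to a ppav $A$ with $\Theta$ nonsingular, pulling $\theta$ back to an odd multiple of $[\Theta_{C_1}]$. This gives $f_1:C_1\to A$ of odd exponent. Let $f_2:C_2\to A$ be a general complete intersection curve of divisors in $|4\Theta|$; its exponent is even.

Take $C\subset C_1\times C_2$ general in $|L_1\boxtimes L_2|$, with $L_1,L_2$ very ample and $\deg L_2$ odd. Then $f=f_1+f_2$ has odd exponent. By Lefschetz it is surjective on $H_1(-,\mathbf Z)$, so $u$ is injective. Thus $A$ is a Prym–Tyurin variety of odd exponent with nonsingular theta divisor. By 3.1(a), no translate of $\Theta_C$ cuts a multiple of a theta divisor on it; whether such a translate always exists was left open in [I].

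(iv) We do not know whether the bound is sharp for $p\ge5$. Nor do we decide whether every ppav arises from some correspondence without fixed points, a question also recorded in [I].

## 4. Further considerations: exponent three

By Theorem 3.1, an odd exponent with $n=0$ forces the same bound as for a jacobian. For $m=3$ we can identify $A$. We use two known results on an indecomposable ppav of dimension $g\ge2$:

- $\Theta$ is irreducible and normal [EL].
- If $\Theta$ is the sum of an irreducible curve and an irreducible subvariety of dimension $g-2$, then $(A,\Theta)$ is a jacobian ([S], Theorem 1).

**4.1 Lemma** *Let $g\ge2$, let $(C,f)$ have exponent three with $f$ birational onto its image, and let $D$ be a Kanev correspondence without fixed points. Then the set*
$$\{(y,x_1,x_2):\ x_1\ne x_2,\ (x_1,y)\in D,\ (x_2,y)\in D\}$$
*contains an irreducible curve on which $f(y)+f(x_1)+f(x_2)$ is not constant.*

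**Proof.** Since $D$ misses $\Delta$, it contains no fibre of either projection. Near a general point $y$ write $D|_{C\times\{y\}}=\sum_{i=1}^l n_i\,x_i(y)$, with distinct nonconstant branches $x_i$. Let $v$ and $v_i$ be the derivatives of $f(y)$ and $f(x_i(y))$. From $f_*\gamma_D=f_*-f_*uf_*=-2f_*$ we get
$$\sum n_iv_i=-2v.\tag{4}$$
In particular $l\ge1$.

We claim that if $v_i=\lambda v$ identically, with $\lambda\in\mathbf Q$, then $\lambda=\pm1$. Write $\lambda=r/s$, where $r\ne 0$, and put $\Gamma=f(C)$. The images $r\Gamma$ and $s\Gamma$ under multiplication are translates of each other. For $j\neq0$ let $G_j$ be the group of $j$-torsion points stabilizing $\Gamma$. It acts freely on $C$. The curve $j\Gamma$ has normalization $C/G_j$ and class $j^2[\Gamma]/|G_j|$. Comparing genera gives $|G_r|=|G_s|$, and comparing classes then gives $r^2=s^2$. This proves the claim.

Suppose the Lemma is false, so that $v_i+v_j=-v$ whenever $i\ne j$. There are four cases.

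- If $l\ge3$, then $v_i=-v/2$ for all $i$, against the claim.
- If $l=2$ and $n_1\ne n_2$, then (4) shows that $v_1$ and $v_2$ are rational multiples of $v$. They equal $\pm v$, so their sum cannot be $-v$.
- If $l=2$ and $n_1=n_2$, then (4) gives $n_1=n_2=2$.
- If $l=1$, then (4) and the claim give $n_1=2$.

In the last two cases $D=2D'$ for a divisor $D'$. Then $N=1-2\gamma_{D'}$ has odd determinant on $H_1(C,\mathbf Z)$, so it is an isogeny. As $N$ factors through $A$, we get $h\le g$. But $h=3g+\delta$ by Corollary 2.3, a contradiction. *qed*

**4.2 Theorem** *If $(C,f)$ has exponent three and has a Kanev correspondence without fixed points, then $(A,\Theta)$ is a product of jacobians.*

**Proof.** Suppose first that $A=A_1\times A_2$ as a ppav, and write $f=(f_1,f_2)$ and $N=N_1+N_2$ accordingly. Then $f_1$ has exponent three. For $a_2\notin\Theta_2$, the pullback of $\Theta_2$ under $(x,y)\mapsto a_2+f_2(x)-f_2(y)$ misses $\Delta$ and induces $N_2$. Adding it to $D$ gives a Kanev correspondence without fixed points for $f_1$.

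We may therefore assume that $A$ is indecomposable. Suppose that it is not a jacobian, so that $g\ge4$. The degree of $C\to f(C)$ divides three, and it is not three by the criterion of Matsusaka–Ran. Hence $f$ is birational onto its image.

*Step 1: a bundle of rank three.* Let $L$ be as in (1), so that $\chi(L)=0$. Choose a reduced divisor $E$ of large degree on $C$. Taking polar parts gives a map between vector bundles of equal rank on $A$,
$$\varphi:\ \mathrm{pr}_{A*}\big(\mathcal P\otimes L(E)\big)\longrightarrow\bigoplus_{y\in E}Q_{f(y)},$$
whose kernel at $a$ is $H^0(L\otimes P_a)$. By Proposition 2.2 and (3), the divisor of $\det\varphi$ is $3\Theta$. For $y\in E$, the polar part of $S(a,\cdot,y)$ is concentrated at $y$ and is a nonzero constant times $\vartheta(a)$. Hence $\vartheta$ annihilates $\mathcal R=\mathrm{coker}\,\varphi$.

Let $\Theta^\circ$ be the nonsingular locus of $\Theta$. There $\mathcal R$ has depth $g-1$, so it is locally free over $\mathcal O_\Theta$, of rank three. Thus $\mathcal B=\ker(\varphi|_{\Theta^\circ})$ is a vector bundle of rank three with fibres $H^0(L\otimes P_a)$, and $\mathcal B\cong\mathcal R(-\Theta)$.

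Removing $\mathrm{Sing}\,\Theta$, which has codimension at least three in $A$, does not change $H^4(A,\mathbf Q)$. Grothendieck–Riemann–Roch for the inclusion $i$ of $\Theta^\circ$, together with $\mathrm{ch}(\mathcal R)=3\theta$ on $A$, gives $i_*c_1(\mathcal R|_{\Theta^\circ})=3\theta_2$. Therefore
$$i_*c_1(\mathcal B)=-3\theta_2.\tag{5}$$

*Step 2: two families of sections.* For $a\in\Theta$ the section (2) has no pole. Evaluation at $x$, and the sections $S(a,\cdot,y)$, define
$$e_x\in H^0\big(\Theta^\circ,\mathcal B^\vee\otimes Q_{f(x)}\big),\qquad s_y\in H^0\big(\Theta^\circ,\mathcal B(\Theta)\otimes Q_{-f(y)}\big),$$
with $\langle e_x,s_y\rangle=S(\cdot,x,y)$.

None of these sections vanishes along a prime divisor $W$ of $\Theta$. Otherwise (2) would show that a translate of $W+f(C)$ or of $W-f(C)$ lies in $\Theta$. Since $f(C)$ generates $A$, this translate would equal $\Theta$, contradicting [S].

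It follows that $e_{x_1}\wedge e_{x_2}\neq0$ whenever $f(x_1)\ne f(x_2)$. Indeed, if the two sections were proportional, their ratio would trivialize $Q_{f(x_1)-f(x_2)}$ on the normal variety $\Theta$, whereas $H^0(\Theta,Q_b)=0$ for $b\ne0$. In the same way $s_{y_1}\wedge s_{y_2}\ne0$ whenever $f(y_1)\ne f(y_2)$.

*Step 3: a curve summand.* Let $(y,x_1,x_2)$ be a general point of the curve of Lemma 4.1, and put $b=f(y)+f(x_1)+f(x_2)$. Since $f$ is birational, $f(x_1)\ne f(x_2)$. By (2), both $e_{x_1}$ and $e_{x_2}$ annihilate $s_y$. Using $\bigwedge^2\mathcal B^\vee=\mathcal B\otimes\det\mathcal B^\vee$, we get
$$e_{x_1}\wedge e_{x_2}=c\cdot s_y,\qquad 0\ne c\in H^0\big(\Theta^\circ,\det\mathcal B^\vee\otimes\mathcal O(-\Theta)\otimes Q_b\big).$$
Here $c$ is regular because $s_y$ does not vanish along a divisor.

Now apply Lemma 4.1 to the transpose of $D$, and fix a general triple $(x,y_1,y_2)$ with $(x,y_1),(x,y_2)\in D$. Putting $b'=f(x)+f(y_1)+f(y_2)$, we get similarly
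$$s_{y_1}\wedge s_{y_2}=c'\cdot e_x,\qquad 0\ne c'\in H^0\big(\Theta^\circ,\det\mathcal B\otimes\mathcal O(2\Theta)\otimes Q_{-b'}\big).$$
Let $W'$ be the closure of the divisor of $c'$. By (5), its class in $A$ is $-3\theta_2+4\theta_2=\theta_2$.

By normality, $cc'$ extends to a section of $\mathcal O(\Theta)\otimes Q_{b-b'}$ on $\Theta$. For $b\ne b'$ every such section is a multiple of $\vartheta(a+b-b')$, since $Q_{b-b'}$ has no cohomology on $A$. Hence $W'+b-b'\subset\Theta$. As $(y,x_1,x_2)$ varies, the point $b-b'$ describes an irreducible curve $\Gamma'$, and $W'+\Gamma'\subset\Theta$.

The components of $W'$ cannot all be invariant under $\Gamma'-\Gamma'$, because contraction with a nonzero tangent vector never annihilates $\theta_2$. So some component $W$ satisfies $W+\Gamma'=\Theta$. This contradicts [S]. *qed*

## 5. Examples

**5.1** For an étale double cover $C\to C_0$, the graph of the involution is a Kanev correspondence with $n=0$ and $m=2$. Theorem 3.1 gives the bound $g-6$ for Pryms without any use of Brill–Noether theory.

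Kanev's covers of $\mathbf P^1$ of degree 27 and 56, whose local monodromies are reflections in $W(E_6)$ and $W(E_7)$, have $n=0$ and exponents 6 and 12 [K2]. For them the bound is $g-10$. The first family dominates $\mathcal A_6$ [ADFIO], where the general theta divisor is nonsingular. So Corollary 3.2 is optimal for $g=6$.

**5.2** Let $X$ be a nonsingular Fano threefold whose Picard group is generated by $H=-K_X$. Let $(JX,\Theta)$ be its intermediate jacobian, of dimension $g>0$. By a *line* we mean a nonsingular rational curve $\ell\subset X$ with $H\cdot\ell=1$.

Assume that a nonsingular projective curve $F$, possibly disconnected, is an open subscheme of the Hilbert scheme of $X$ and parametrizes lines. Let $kH$ be the class of the surface swept by these lines, and put
$$m(X)=\frac{\frac12\deg K_F-k}{g}.\tag{6}$$

**Proposition** *Either $\Theta$ is reducible, or $m(X)$ is an integer and $\dim\mathrm{Sing}\,\Theta\ge g-2p$ for every prime $p$ not dividing $m(X)$.*

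**Proof.** The computation of the incidence correspondence goes back to [CG], [T] and [BM]. We include it to check the absence of fixed points.

Let $C$ be a component of $F$, of genus $h$. Let $\pi:Z\to C$ be the universal line and $e:Z\to X$ the evaluation map. The normal bundle of each line has degree $-1$ and a one-dimensional space of sections. So it is $\mathcal O\oplus\mathcal O(-1)$, and its nonzero sections vanish nowhere. Therefore $e$ is an immersion.

Next, $e$ is birational onto its image $R$. Indeed, the induced map to the normalization $R^\nu$ is finite and unramified, hence étale. The images of the fibres of $\pi$ in the nonsingular surface $R^\nu$ are distinct, algebraically equivalent, nonsingular curves with trivial normal bundle. They are therefore disjoint.

Consequently $Z\times_XZ$ is the disjoint union of the diagonal and of a scheme $Z'$ which is empty or of pure dimension one. By the excess intersection formula ([Fu], §6.3), the contribution of the diagonal to $(e\times e)^*[\Delta_X]$ is $c_1(e^*T_X/T_Z)$. This class has degree $-1$ on the fibres of $\pi$. Thus
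$$(\pi\times\pi)_*(e\times e)^*[\Delta_X]=-\Delta+D,\tag{7}$$
where $D$ is effective and supported on the image of $Z'$. Since $e$ is injective on each fibre of $\pi$, the divisor $D$ misses $\Delta$. Its degree is $\delta=1+R\cdot\ell$.

Let $f:C\to JX$ be the Abel–Jacobi map. On lattices, $f_*$ is $e_*\pi^*:H^1(C)\to H^3(X)$. The polarization of $JX$ is minus the cup product, so the transpose $u$ is $-\pi_*e^*$. Hence (7) reads $\gamma_D=1-N$, and $D$ is a Kanev correspondence without fixed points.

If $\Theta$ is irreducible, Corollary 2.3 shows that $(C,f)$ has exponent $(h-1-R\cdot\ell)/g$. The sum of these integers over the components of $F$ is $m(X)$. A prime not dividing $m(X)$ fails to divide at least one of them, and Theorem 3.1 applies to that component. *qed*

If $\Theta$ is reducible, then $\dim\mathrm{Sing}\,\Theta=g-2$ and the bounds below hold trivially. Moreover $\dim\mathrm{Sing}\,\Theta$ is upper semicontinuous, so in each family it suffices to treat a general member.

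We write $\mathcal S$ for the dual of the tautological subbundle on a Grassmannian of lines, and $c_1,c_2$ for its Chern classes. In each case $kH^3=c_1\cdot F$. These invariants are classical (see [T], [Ma]); we recompute them.

5.2.1 – Let $X\subset\mathbf P^4$ be a general quartic, so that $g=30$. Then $F\subset G(2,5)$ is the zero scheme of a general section of $\mathrm{Sym}^4\mathcal S$, and it is a nonsingular curve by Bertini's theorem. We have $K_F=5c_1$ and
$$c_1\cdot F=32\,c_1^2c_2\,(3c_1^2+4c_2)=320 .$$
Hence $k=80$ and $m(X)=(800-80)/30=24$. With $p=5$ we obtain $\dim\mathrm{Sing}\,\Theta\ge20$.

5.2.2 – Let $X\subset\mathbf P^5$ be a general intersection of a quadric and a cubic, so that $g=20$. Then $F\subset G(2,6)$ is the zero scheme of a general section of $\mathrm{Sym}^2\mathcal S\oplus\mathrm{Sym}^3\mathcal S$. We have $K_F=3c_1$ and
$$c_1\cdot F=36\,c_1^2c_2^2\,(2c_1^2+c_2)=180 .$$
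Hence $k=30$ and $m(X)=(270-30)/20=12$. With $p=5$ we obtain $\dim\mathrm{Sing}\,\Theta\ge10$.

5.2.3 – Let $X$ be the double cover $w^2=\Phi$ of $\mathbf P^3$, with $\Phi$ a general sextic, so that $g=52$. The curves in $X$ which map isomorphically onto lines of $\mathbf P^3$ form an open subscheme $F$ of the Hilbert scheme. It is the scheme of pairs $(\ell,q)$, in the total space of $\mathrm{Sym}^3\mathcal S$ over $G(2,4)$, such that $q^2=\Phi|_\ell$. It is finite over $G(2,4)$, hence projective. The variety of all triples $(\ell,q,\Phi)$ is nonsingular, so $F$ is a nonsingular curve by generic smoothness. Adjunction gives
$$K_F=(-4-6+21)\,c_1=11c_1 .$$

Squaring of binary cubics is a finite $\mathrm{GL}_2$-equivariant map. So the direct image of $[F]$ in $G(2,4)$ is the quotient of the two top Chern classes, taken as polynomials in the Chern roots of $\mathcal S$:
$$\frac{c_7(\mathrm{Sym}^6\mathcal S)}{c_4(\mathrm{Sym}^3\mathcal S)}=48\,c_1\,(5c_1^2+16c_2).$$
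Therefore $c_1\cdot F=1248$, $k=624$ and $m(X)=(6864-624)/52=120$. With $p=7$ we obtain $\dim\mathrm{Sing}\,\Theta\ge38$.
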